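\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\Rb}{\overline{R}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Quadratic Gr\"obner bases for dilated lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a lattice polytope of dimension $d$. We prove that the toric ideal
of $cP$ has a Gr\"obner basis of quadratic binomials for every integer
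$c\geq d$, and we extend this to Minkowski sums of dilated polytopes. For
$d\geq 3$ we also prove that the ring of $(d-1)P$ is Koszul, by constructing a
quadratic Gr\"obner basis after a linear change of variables. The factor $d-1$
cannot be lowered, so this is the optimal form of a theorem of Bruns, Gubeladze
and Trung.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and let $P\subset\bR^n$ be a polytope with vertices in
$\bZ^n$. The \defi{Ehrhart ring} of $P$ is the graded algebra
\[
R(P):=\bigoplus_{j\geq 0}\ \bigoplus_{u\in jP\cap\bZ^n} k\cdot z^ut^j .
\]
Let $S(P)$ be the polynomial ring with a variable $x_u$ for each lattice point
$u$ of $P$. The \defi{toric ideal} $I_P$ is the kernel of the map
$S(P)\to R(P)$ sending $x_u$ to $z^ut$, and we call $P$ \defi{normal} if this
map is surjective. Ehrhart rings are the section rings of ample line bundles on
projective toric varieties. Replacing $P$ by its dilation $cP$ amounts to taking
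the $c$-th power of the line bundle.

The equations of a projective variety become simpler as the embedding becomes
more positive. A standard graded algebra defined by a Gr\"obner basis of
quadrics is Koszul, and a Koszul algebra is defined by quadrics. Neither
implication can be reversed, even for toric rings~\cite{OH}. Recently the base
polytope of the Fano matroid was shown to have no quadratic Gr\"obner
basis~\cite{BCLLM,DFMR}, although its ideal is generated by quadrics. On the
other hand, high Veronese subrings of a standard graded algebra are
Koszul~\cite{Ba}. Eisenbud, Reeves and Totaro~\cite{ERT} showed that they have
quadratic Gr\"obner bases after a general change of variables.

For polytopes one looks for bounds that depend only on $d=\dim P$. The polytope
$cP$ is normal for $c\geq d-1$ by~\cite{EW,LTZ,BGT}. Bruns, Gubeladze and
Trung~\cite{BGT} proved that $R(cP)$ is Koszul for $c\geq d$. Ogata~\cite{Og}
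proved that $I_{cP}$ is generated by quadrics already for $c=d-1$ when
$d\geq 3$; see~\cite{HSS} for higher syzygies. Two questions are left by these
results.

\begin{question}\label{Q:main}
Let $P$ be a lattice polytope of dimension $d$.
\begin{enumerate}
\item Is there a bound, depending only on $d$, beyond which $I_{cP}$ has a
quadratic Gr\"obner basis?
\item If $d\geq 3$, is $R\big((d-1)P\big)$ Koszul?
\end{enumerate}
\end{question}

The first question has been approached through triangulations, since a regular
unimodular flag triangulation yields a quadratic Gr\"obner
basis~\cite[Chapter~8]{St}. Polygons are treated in~\cite{BGT}. In any
dimension, the theorem of Knudsen, Mumford and Waterman~\cite{KKMS} leads to
such a triangulation of $cP$ for some $c$ depending on $P$;
see~\cite{BGT,HPPS}. The effective version in~\cite{HPPS} involves the volume of
$P$. Liu~\cite{Liu} constructed unimodular triangulations of all sufficiently
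large dilations, again with a threshold depending on $P$. We know of no earlier
bound of the kind asked for in Question~\ref{Q:main}(1) that is valid in all
dimensions.

We answer both questions affirmatively. For the first one, the bound is $d$
itself.

\begin{theorem}\label{T:binomial}
Let $P$ be a lattice polytope of dimension $d\geq1$. For every integer
$c\geq d$, the ideal $I_{cP}$ has a Gr\"obner basis of quadratic binomials.

More generally, let $P_1,\dots,P_m\subset\bR^n$ be lattice polytopes and let
$c_1,\dots,c_m$ be positive integers such that
\begin{equation}\label{E:bounds}
c_1\geq\dim P_1\qquad\text{and}\qquad c_i\geq\dim P_i+1\quad(2\leq i\leq m).
\end{equation}
Then $Q=c_1P_1+\dots+c_mP_m$ is normal and $I_Q$ has a Gr\"obner basis of
quadratic binomials.
\end{theorem}

The normality of such sums was known~\cite{Hi}. Allowing several summands gives
a statement about all sufficiently ample line bundles.

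\begin{cor}\label{C:ample}
Let $X$ be a normal projective toric variety. There is an ample line bundle
$L_0$ on $X$ such that, for every nef line bundle $N$, the ideal of $X$ in the
embedding by $|L_0\otimes N|$ has a Gr\"obner basis of quadratic binomials.
\end{cor}

\begin{theorem}\label{T:koszul}
Let $P$ be a lattice polytope of dimension $d\geq3$ and let $c\geq d-1$ be an
integer. Then $R(cP)$ is Koszul. If $k$ is infinite, then $I_{cP}$ has a
quadratic Gr\"obner basis after a linear change of variables. If $P$ is a
simplex, then $I_{cP}$ has a quadratic Gr\"obner basis in the variables $x_u$,
over any field.
\end{theorem}

Both numerical hypotheses in Theorem~\ref{T:koszul} are necessary
(see~\S\ref{S:sharp}).

\begin{remark}
The initial ideals that we construct need not be squarefree, so our results do
not produce unimodular triangulations. We also leave open whether the change of
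variables in Theorem~\ref{T:koszul} can always be avoided when $c=d-1$.
\end{remark}

Like Bruns, Gubeladze and Trung, we begin with a regular triangulation of the
undilated polytope, which we do not require to be unimodular. Its minimal
non-faces may be large, and they threaten to contribute initial monomials of
high degree. To prevent this, we choose a term order that moves as many distinct
vertices as possible into one factor of a monomial. That factor then involves
every vertex that occurs in the monomial, apart from a cone point. Ordering the
variables of a Veronese ring by multiplicities, in order to avoid a change of
variables, is to our knowledge an idea of Shibuta~\cite{Sh}. For
Theorem~\ref{T:koszul} we extend the Cohen--Macaulay case of the bound
of~\cite{ERT} to rings that are not generated in degree one.

Notation and a criterion for quadratic Gr\"obner bases are set up in
\S\ref{S:notation}. In \S\ref{S:cayley} we attach coordinates to the lattice
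points of a Minkowski sum. In \S\ref{S:moves} we define the term order for
Theorem~\ref{T:binomial} and study the monomials that quadrics cannot reduce.
Veronese subrings of Cohen--Macaulay rings are the subject of
\S\ref{S:veronese}. In \S\ref{S:final} we deduce the results above and discuss
their sharpness.

\section{Notation and background on lattice polytopes}\label{S:notation}

\subsection{Ehrhart rings}
For a graded ring $R$ we write $R^{(c)}:=\bigoplus_j R_{jc}$, with $R_{jc}$
placed in degree $j$. Thus $R(cP)=R(P)^{(c)}$. A graded $k$-algebra $B$ with
$B_0=k$ is \defi{Koszul} if $\Tor_i^B(k,k)$ is concentrated in degree $i$ for
every $i$. This forces $B$ to be generated in degree one.

Let $P$ have dimension $d$ and let $R=R(P)$. We use the following standard
facts, for which we refer to~\cite{BG}. The ring $R$ is Cohen--Macaulay of
dimension $d+1$ by Hochster's theorem~\cite{Ho}, and it is finite over the
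subalgebra generated by the monomials of the vertices. If $k$ is infinite, there
are therefore algebraically independent $y_0,\dots,y_d\in R_1$ such that $R$ is
a finite free graded module over $k[y_0,\dots,y_d]$. The Hilbert series of
$\Rb:=R/(y_0,\dots,y_d)$ is the numerator of the Ehrhart series of $P$, which
has degree at most $d$. Hence
\begin{equation}\label{E:top}
\Rb_j=0\qquad\text{for } j>d .
\end{equation}
If $P$ is a simplex, then over any field we may take for the $y_i$ the monomials
of the vertices. In this case $R$ has a basis of monomials over
$k[y_0,\dots,y_d]$, given by the lattice points of the half-open fundamental
parallelepiped.

The next lemma is the main step in the normality bound of~\cite{EW,LTZ,BGT}. We
recall its proof.

\begin{lemma}\label{L:EW}
If $P$ has dimension $d\geq1$ and $R=R(P)$, then $R_d=R_1R_{d-1}$.
\end{lemma}

\begin{proof}
Triangulate $P$ into lattice simplices whose only lattice points are their
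vertices. A lattice point $u$ of $dP$ can be written as
$u=\sum_{i=0}^d\mu_iv_i$, where the $v_i$ are the vertices of one of these
simplices, $\mu_i\geq0$ and $\sum\mu_i=d$. If all the $\mu_i$ were smaller than
one, then $\sum(1-\mu_i)v_i$ would be a lattice point in the relative interior
of that simplex. Hence some $\mu_i$ is at least one, and $u-v_i\in(d-1)P$.
\end{proof}

\subsection{Term orders}
A \defi{weight} on a polynomial ring $S$ assigns a real number to each variable,
and is extended additively to monomials. Our term orders compare monomials first
by degree, then by a finite list of weights, and finally by a fixed term order.
At each step the monomial with the smaller value is the smaller one. Since the
degree is compared first, the weights may have any sign.

\begin{definition}
Let $I\subset S$ be a homogeneous ideal and fix a term order. A monomial is
\defi{locally standard} if none of its divisors of degree two is the initial
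monomial of an element of $I$.
\end{definition}

\begin{lemma}\label{L:criterion}
If the locally standard monomials are linearly independent modulo $I$, then $I$
has a Gr\"obner basis of quadrics.
\end{lemma}

\begin{proof}
For each quadratic monomial in the initial ideal of $I$, choose a quadric in $I$
with that initial monomial. On division by these quadrics, an element of $I$
leaves a remainder that lies in $I$ and is a combination of locally standard
monomials. The remainder is therefore zero.
\end{proof}

Reduced Gr\"obner bases of toric ideals consist of
binomials~\cite[Chapter~4]{St}. So if $I$ is toric, the quadrics in
Lemma~\ref{L:criterion} may be taken to be binomials.

\section{Remarks on triangulations of Cayley polytopes}\label{S:cayley}

In this section and the next, $P_i$, $c_i$ and $Q$ are as in
Theorem~\ref{T:binomial}. The reader interested only in dilations may take
$m=1$.

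Let $e_1,\dots,e_m$ be the standard basis of $\bR^m$ and set
\[
V_i:=\{(p,e_i): p\text{ is a vertex of }P_i\},\qquad V:=V_1\cup\dots\cup V_m .
\]
The convex hull of $V$ is the \defi{Cayley polytope} of $P_1,\dots,P_m$. Let
$C\subset\bR^n\times\bR^m$ be the cone spanned by $V$. For $j\geq0$, let $M_j$
be the set of lattice points of $C$ whose last $m$ coordinates are
$(jc_1,\dots,jc_m)$. Projection to $\bR^n$ identifies $M_j$ with $jQ\cap\bZ^n$,
compatibly with addition. We index the variables of $S(Q)$ by $M_1$.

Fix $v_0\in V_1$, and let $\Delta$ be a pulling triangulation of the Cayley
polytope in which $v_0$ is pulled first. We regard the faces of $\Delta$ as
subsets of $V$. This triangulation is regular, and each of its maximal faces
contains $v_0$; see~\cite[Chapter~8]{St} or~\cite[\S4.3]{DRS}. Regularity means
that there are linear forms $\ell_F$, indexed by the maximal faces $F$, such
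that the function $\psi:=\max_F\ell_F$ on $C$ agrees with $\ell_F$ exactly on
the cone spanned by $F$.

Every $u\in C$ has a unique expression
\[
u=\sum_{v\in V}\lambda_v(u)\,v
\]
in which $\lambda_v(u)\geq0$ and $\supp(u):=\{v:\lambda_v(u)>0\}$ is a face of
$\Delta$. For $u\in M_j$ we have
\begin{equation}\label{E:sum}
\sum_{v\in V_i}\lambda_v(u)=jc_i\qquad(1\leq i\leq m).
\end{equation}

\begin{definition}
A point $u\in M_1$ is \defi{pure} if all the $\lambda_v(u)$ are integers. Points
$u_1,\dots,u_r\in C$ are \defi{compatible} if the union of their supports is a
face of $\Delta$.
\end{definition}

The functions $\lambda_v$ are additive on compatible points. The description of
$\psi$ as a maximum gives
\begin{equation}\label{E:convex}
\psi(u+u')\leq\psi(u)+\psi(u'),
\end{equation}
with equality if and only if $u$ and $u'$ are compatible.

The hypothesis~\eqref{E:bounds} enters only through the next two lemmas.

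\begin{lemma}\label{L:size}
A face of $\Delta$ contains at most $c_i$ elements of $V_i\setminus\{v_0\}$.
\end{lemma}

\begin{proof}
A maximal face is affinely independent, so it contains at most $\dim P_i+1$
elements of $V_i$. For $i=1$, one of them is $v_0$.
\end{proof}

\begin{lemma}\label{L:split}
Let $j\geq2$. Every $u\in M_j$ is a sum $u'+u''$ of compatible points
$u'\in M_{j-1}$ and $u''\in M_1$, with $u''$ pure. In particular $Q$ is normal.
\end{lemma}

\begin{proof}
Fix $i$. By~\eqref{E:sum}, the fractional parts of the numbers $\lambda_v(u)$,
for $v\in V_i$, add up to an integer. At most $\dim P_i+1$ of them are non-zero,
so this integer is at most $\dim P_i\leq c_i$. Hence
\[
\sum_{v\in V_i}\lfloor\lambda_v(u)\rfloor\geq(j-1)c_i\geq c_i .
\]
Choose integers $0\leq a_v\leq\lambda_v(u)$ with $\sum_{v\in V_i}a_v=c_i$ for
every $i$. The points $u'':=\sum a_vv$ and $u':=u-u''$ have the required
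properties.
\end{proof}

\section{Exchange moves and locally standard monomials}\label{S:moves}

Enumerate $V$ as $v_0,v_1,\dots,v_N$. For an integer $j\geq1$, define the
\defi{price} of the $j$-th copy of $v_h$ to be
\[
\pi(v_h,j):=(N+1)j-h .
\]
The function $\pi$ is injective and is increasing in $j$. Moreover
\begin{equation}\label{E:cheap}
\pi(v,j)\leq N\quad\Longleftrightarrow\quad j=1\text{ and }v\neq v_0 .
\end{equation}
The \defi{cost} of a point $u\in M_1$ is
\[
f(u):=\sum_{v\in V}\ \sum_{j=1}^{\lceil\lambda_v(u)\rceil}\pi(v,j).
\]
Choose a total order $\prec$ on $M_1$ in which the points that are not pure
precede the pure ones, and in which each of these two groups is listed by weakly
increasing cost.

We compare monomials of the same degree in $S(Q)$ by the following rules, in
this order.
\begin{enumerate}
\item[(a)] Compare the weights, where $x_u$ has weight $\psi(u)$.
\item[(b)] Compare the numbers of factors $x_u$ with $u$ not pure.
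\item[(c)] Use the reverse lexicographic order: find the $\prec$-first $u$ for
which the exponents of $x_u$ differ, and declare the monomial with the larger
exponent to be the smaller one.
\end{enumerate}
For the rest of the section, locally standard monomials are taken with respect
to $I_Q$ and this term order.

\begin{lemma}\label{L:local}
Let $x_{u_1}\cdots x_{u_r}$ be locally standard, with
$u_1\preceq\dots\preceq u_r$.
\begin{enumerate}
\item\label{I:pair} Any two of the points $u_1,\dots,u_r$ are compatible.
\item\label{I:pure} The points $u_2,\dots,u_r$ are pure.
\item\label{I:exchange} Let $v$ and $v'$ be distinct elements of the same set
$V_i$. If $\lambda_v(u_1)\geq1$, and if $v'\in\supp(u_j)$ for some $j\geq2$,
then
\[
\pi\big(v,\lceil\lambda_v(u_1)\rceil\big)<
\pi\big(v',\lceil\lambda_{v'}(u_1)\rceil+1\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\neq l$, write $u_j+u_l=u'+u''$ as in Lemma~\ref{L:split}, so that
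$x_{u_j}x_{u_l}-x_{u'}x_{u''}\in I_Q$. If $u_j$ and $u_l$ were not compatible,
then $x_{u'}x_{u''}$ would be the smaller monomial, by~\eqref{E:convex} and
rule~(a). This proves~\eqref{I:pair}, and shows that rule~(a) gives a tie. If
neither $u_j$ nor $u_l$ were pure, then $x_{u'}x_{u''}$ would be smaller by
rule~(b). So at most one factor is not pure, and~\eqref{I:pure} follows from the
choice of $\prec$.

In the situation of~\eqref{I:exchange} we have $\lambda_{v'}(u_j)\geq1$, because
$u_j$ is pure. Consider the exchange
\[
u_1':=u_1-v+v',\qquad u_j':=u_j+v-v' .
\]
Both points lie in $M_1$, and their supports are contained in the face
$\supp(u_1)\cup\supp(u_j)$. Their coordinates $\lambda$ are thus obtained from
those of $u_1$ and $u_j$ by adding or subtracting one at $v$ and $v'$. In
particular the exchange preserves purity, and neither rule~(a) nor rule~(b)
separates $x_{u_1}x_{u_j}$ from $x_{u_1'}x_{u_j'}$. We have
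\[
f(u_1')-f(u_1)=\pi\big(v',\lceil\lambda_{v'}(u_1)\rceil+1\big)
-\pi\big(v,\lceil\lambda_v(u_1)\rceil\big),
\]
which is non-zero since $\pi$ is injective. If it were negative, we would have
$u_1'\prec u_1\preceq u_j$. Then $x_{u_1'}x_{u_j'}$ would be smaller than
$x_{u_1}x_{u_j}$ by rule~(c), a contradiction.
\end{proof}

The complex $\Delta$ need not be flag, so pairwise compatibility does not in
general imply compatibility. The following proposition is the reason for our
choice of prices.

\begin{prop}\label{P:compatible}
In the setting of Lemma~\ref{L:local}, we have
\[
\supp(u_j)\subset\supp(u_1)\cup\{v_0\}\qquad\text{for all }j.
\]
In particular, $u_1,\dots,u_r$ are compatible.
\end{prop}

\begin{proof}
Suppose that some $v'\in V_i\setminus\{v_0\}$ lies in $\supp(u_j)$ but not in
$\supp(u_1)$. If $v\in V_i$ satisfies $\lambda_v(u_1)\geq1$, then
Lemma~\ref{L:local}\eqref{I:exchange} gives
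\[
\pi\big(v,\lceil\lambda_v(u_1)\rceil\big)<\pi(v',1)\leq N .
\]
By~\eqref{E:cheap}, this forces $v\neq v_0$ and $\lambda_v(u_1)=1$. Therefore
$\lambda_v(u_1)\leq1$ for all $v\in V_i$, and the inequality is strict if
$v=v_0$. By~\eqref{E:sum}, the coordinates of $u_1$ on $V_i\setminus\{v_0\}$ add
up to more than $c_i-1$, so at least $c_i$ of them are non-zero. Counting $v'$
as well, the set $\supp(u_1)\cup\supp(u_j)$ contains at least $c_i+1$ elements
of $V_i\setminus\{v_0\}$. This set is a face by
Lemma~\ref{L:local}\eqref{I:pair}, which contradicts Lemma~\ref{L:size}.

Finally, $\supp(u_1)\cup\{v_0\}$ is a face, because every maximal face contains
$v_0$.
\end{proof}

\begin{prop}\label{P:unique}
A locally standard monomial $x_{u_1}\cdots x_{u_r}$ is determined by the sum
$u=u_1+\dots+u_r\in M_r$.
\end{prop}

\begin{proof}
Let $x_{u_1'}\cdots x_{u_r'}$ be a second locally standard monomial with sum
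$u$, and list the factors of both monomials in weakly increasing order. Divisors
of locally standard monomials are locally standard. By induction on $r$, it is
therefore enough to prove that $u_1=u_1'$.

Put $\alpha_v:=\lambda_v(u_1)$ and $\beta_v:=\lambda_v(u_1')$. By
Proposition~\ref{P:compatible},
\[
\lambda_v(u)=\sum_j\lambda_v(u_j)=\sum_j\lambda_v(u_j')\qquad(v\in V).
\]
Together with Lemma~\ref{L:local}\eqref{I:pure}, this shows that
$\alpha_v-\beta_v$ is an integer for every $v$. Suppose that $u_1\neq u_1'$.
By~\eqref{E:sum}, there are $v$ and $v'$ in the same set $V_i$ with
\[
\alpha_v\geq\beta_v+1\qquad\text{and}\qquad\beta_{v'}\geq\alpha_{v'}+1 .
\]
In particular $\alpha_v\geq1$. Since $\lambda_{v'}(u)\geq\beta_{v'}>\alpha_{v'}$,
we also have $v'\in\supp(u_j)$ for some $j\geq2$. Now
Lemma~\ref{L:local}\eqref{I:exchange} yields
\[
\pi\big(v,\lceil\alpha_v\rceil\big)<\pi\big(v',\lceil\alpha_{v'}\rceil+1\big)
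\leq\pi\big(v',\lceil\beta_{v'}\rceil\big).
\]
The same reasoning for the second monomial, with the roles of $v$ and $v'$
reversed, gives
$\pi(v',\lceil\beta_{v'}\rceil)<\pi(v,\lceil\alpha_v\rceil)$. This is a
contradiction.
\end{proof}

\section{Veronese subrings of Cohen--Macaulay rings}\label{S:veronese}

For $Q=(d-1)P$, both lemmas of \S\ref{S:cayley} can fail. We dispense with the
triangulation by passing to a system of parameters, and we allow two factors of
a monomial to be impure. The argument is not specific to toric rings.

\begin{theorem}\label{T:veronese}
Let $R$ be a commutative graded $k$-algebra with $R_0=k$. Suppose that $R$ is a
finite free module over a polynomial subring $A=k[y_0,\dots,y_d]$, with
$y_i\in R_1$. Put $\Rb:=R/(y_0,\dots,y_d)$, and let $c$ be a positive integer
such that
\begin{enumerate}
\item\label{I:vanish} $\Rb_j=0$ for $j\geq2c$;
\item\label{I:product} $\Rb_{a+c}=\Rb_a\Rb_c$ for $0<a<c$.
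\end{enumerate}
Let $W$ be a homogeneous basis of $R$ over $A$ that contains $1$. Then $R^{(c)}$
is generated by the elements $w\mu$ of degree $c$, where $w\in W$ and $\mu$ is a
monomial of $A$. The ideal of relations among these generators has a quadratic
Gr\"obner basis.
\end{theorem}

We keep these hypotheses throughout the section. Let $W_a$ be the set of
elements of $W$ of degree $a$. Let $S$ be the polynomial ring with a variable
$x_{w,\mu}$ for each generator $w\mu$, and let $I$ be the kernel of
$S\to R^{(c)}$. A variable $x_{w,\mu}$ with $w\in W_a$ is \defi{pure} if $a=0$,
\defi{light} if $0<a<c$, and \defi{heavy} if $a=c$.

Choose a function $\tau\colon W\to\bR$ such that, for each $0<a<c$, the sums
$\tau(w)+\tau(w')$ with $(w,w')\in W_a\times W_c$ are distinct. Call such a pair
\defi{selected} if its product in $\Rb_{a+c}$ is not in the span of the products
of the pairs in $W_a\times W_c$ with smaller sum. The product of a pair that is
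not selected is then a combination, in $\Rb$, of products of selected pairs with
smaller sum. By~\eqref{I:product}, the products of the selected pairs in
$W_a\times W_c$ form a basis of $\Rb_{a+c}$. By~\eqref{I:vanish}, the set
\[
W':=W_0\cup\dots\cup W_c\cup\{ww':(w,w')\text{ is selected}\}
\]
maps to a basis of $\Rb$. Since $R$ is free, Nakayama's lemma shows that $W'$ is
a basis of $R$ over $A$.

For non-constant monomials $\mu,\mu'$ of $A$, write $\mu\trianglelefteq\mu'$ if
$i\leq j$ whenever $y_i$ divides $\mu$ and $y_j$ divides $\mu'$. This relation
is transitive.

\begin{definition}
A monomial of $S$ is \defi{reduced} if it satisfies the following conditions,
where factors are counted with multiplicity.
\begin{itemize}
\item It has at most one light factor and at most one heavy factor.
\item If it has a light factor $x_{w,\mu_0}$ and a heavy factor $x_{w',1}$, then
$(w,w')$ is selected.
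\item Its pure factors can be listed as $x_{1,\mu_1},\dots,x_{1,\mu_l}$ with
$\mu_1\trianglelefteq\dots\trianglelefteq\mu_l$. If there is a light factor
$x_{w,\mu_0}$, then also $\mu_0\trianglelefteq\mu_j$ for $1\leq j\leq l$.
\end{itemize}
\end{definition}

Each condition can be tested on pairs of factors. Hence a monomial is reduced if
and only if all of its divisors of degree two are reduced.

\begin{lemma}\label{L:basis}
The reduced monomials of degree $r$ map bijectively onto the basis of $R_{rc}$
formed by the elements $b\mu$ of degree $rc$, with $b\in W'$ and $\mu$ a
monomial of $A$.
\end{lemma}

\begin{proof}
The image of a reduced monomial has the stated form. Conversely, let $b\mu$ be
given. The element $b$ determines whether light and heavy factors occur, and
which elements of $W$ they carry. Write $\mu$ as a product of variables with
weakly increasing indices. If there is no light factor, then $\deg\mu$ is a
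multiple of $c$, and the pure factors must be the consecutive blocks of length
$c$. If the light factor carries $w\in W_a$, then $\deg\mu$ is a non-negative
integer congruent to $c-a$ modulo $c$. The light factor must receive the first
$c-a$ variables, and the remaining ones are cut into consecutive blocks as
before. In each case there is exactly one reduced monomial with image $b\mu$.
\end{proof}

For $\mu=\prod y_i^{n_i}$, put $\sigma(\mu):=\sum in_i$. We order the monomials
of $S$ by degree, then by the weights $\omega_1,\dots,\omega_5$ of
Table~\ref{Ta:weights} in turn, and then by any term order.

\begin{table}[ht]
\caption{The weights of the variable $x_{w,\mu}$, for $w\in W_a$}
\label{Ta:weights}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Type & $\omega_1$ & $\omega_2$ & $\omega_3$ & $\omega_4$ & $\omega_5$\\
\hline\hline
pure & $0$ & $0$ & $0$ & $0$ & $-\sigma(\mu)^2$\\
light & $a$ & $-a^2$ & $\tau(w)$ & $\sigma(\mu)$ & $0$\\
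heavy & $c$ & $-c^2$ & $\tau(w)$ & $0$ & $0$\\
\hline
\end{tabular}
\end{table}

\begin{lemma}\label{L:reduce}
Every quadratic monomial that is not reduced is the initial monomial of an
element of $I$.
\end{lemma}

\begin{proof}
Let $q=x_{w,\mu}x_{w',\mu'}$ be such a monomial, with $w\in W_a$,
$w'\in W_{a'}$ and $a\leq a'$. We show that $q$ is congruent modulo $I$ to a
combination of smaller monomials. The product of a pure variable and a heavy
variable is reduced, which leaves three cases.

\smallskip\noindent
{\bf Case 1:} Both factors are pure. Write $\mu\mu'=\nu\nu'$, where $\nu$ and
$\nu'$ have degree $c$ and $\nu\trianglelefteq\nu'$. Among the divisors of
$\mu\mu'$ of degree $c$, the monomial $\nu$ is the only one that minimizes
$\sigma$. As $q$ is not reduced, $\sigma(\nu)$ is smaller than both
$\sigma(\mu)$ and $\sigma(\mu')$. Since
$\sigma(\nu)+\sigma(\nu')=\sigma(\mu)+\sigma(\mu')$, we get
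\[
\sigma(\nu)^2+\sigma(\nu')^2>\sigma(\mu)^2+\sigma(\mu')^2 .
\]
Thus $x_{1,\nu}x_{1,\nu'}$ has the same image as $q$, the same weights
$\omega_1,\dots,\omega_4$, and smaller $\omega_5$.

\smallskip\noindent
{\bf Case 2:} One factor is pure and the other is light. Redistribute the
variables of $\mu\mu'$ so that the light factor receives those with the lowest
indices. This preserves the image and the weights $\omega_1,\omega_2,\omega_3$.
It lowers $\omega_4$, because $q$ is not reduced.

\smallskip\noindent
{\bf Case 3:} Neither factor is pure. Write $ww'=\sum_{b\in W'}g_b\,b$, where
$g_b\in A$ is homogeneous of degree $a+a'-\deg b$. Multiply by $\mu\mu'$ and
apply Lemma~\ref{L:basis}. This expresses $q$ modulo $I$ as a combination of
reduced quadratic monomials, and those coming from $b$ have $\omega_1=\deg b$.
They are smaller than $q$ if $\deg b<a+a'$.

It remains to consider the $b$ of degree $a+a'$ with $g_b\neq0$. These are the
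elements of $W'$ that occur in the expansion of $ww'$ in $\Rb$.
\begin{itemize}
\item If $a+a'\leq c$, then the corresponding monomials have
$\omega_2=-(a+a')^2$, which is smaller than $\omega_2(q)=-a^2-a'^2$.
\item If $a+a'>c$ and $a'<c$, then they have
\[
\omega_2=-(a+a'-c)^2-c^2=\omega_2(q)-2(c-a)(c-a')<\omega_2(q).
\]
\item If $a<a'=c$, then $(w,w')$ is not selected, since $q$ is not reduced. The
corresponding monomials have the same $\omega_2$ as $q$ and smaller $\omega_3$.
\item If $a=a'=c$, then there is no such $b$, because $\Rb_{2c}=0$.
\end{itemize}
Hence every monomial in the expression is smaller than $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:veronese}]
By Lemma~\ref{L:basis}, the map $S\to R^{(c)}$ is surjective and the reduced
monomials are linearly independent modulo $I$. By Lemma~\ref{L:reduce}, every
locally standard monomial is reduced. Now apply Lemma~\ref{L:criterion}.
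\end{proof}

\section{Quadratic Gr\"obner bases}\label{S:final}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{T:binomial}]
The first assertion is the case $m=1$ of the second. The polytope $Q$ is normal
by Lemma~\ref{L:split}. Use the term order of \S\ref{S:moves}. By
Proposition~\ref{P:unique}, distinct locally standard monomials map to distinct
monomials of $R(Q)$, so they are linearly independent modulo $I_Q$. The theorem
follows from Lemma~\ref{L:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ample}]
The nef cone of $X$ is rational polyhedral. Nef line bundles correspond to
lattice polytopes of dimension at most $\dim X$, and tensor products correspond
to Minkowski sums~\cite[Chapter~6]{CLS}. By Gordan's lemma, the monoid of nef
classes in $\Pic(X)$ has finitely many generators $N_1,\dots,N_m$. Their product
lies in the interior of the nef cone, so
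\[
L_0:=(N_1\otimes\dots\otimes N_m)^{\otimes(\dim X+1)}
\]
is ample. If $N$ is nef, then the polytope of $L_0\otimes N$ is, up to
translation, of the form $\sum c_iP_i$, where $P_i$ is the polytope of $N_i$ and
$c_i\geq\dim X+1$. Theorem~\ref{T:binomial} applies to this polytope.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:koszul}]
Assume first that $k$ is infinite. Let $R=R(P)$ and choose $y_0,\dots,y_d$ as in
\S\ref{S:notation}. We check the hypotheses of Theorem~\ref{T:veronese}. Since
$d\geq3$, we have $2c\geq2d-2>d$, and the first hypothesis follows
from~\eqref{E:top}. For the second, let $0<a<c$. By~\eqref{E:top}, the space
$\Rb_{a+c}$ vanishes unless $c=d-1$ and $a=1$. In that case
$\Rb_d=\Rb_1\Rb_{d-1}$ by Lemma~\ref{L:EW}.

The generators $w\mu$ of Theorem~\ref{T:veronese} form a basis of $R_c$. They
therefore differ from the monomials of the lattice points of $cP$ by a linear
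change of variables, after which $I_{cP}$ has a quadratic Gr\"obner basis. In
particular $R(cP)$ is Koszul (see~\cite{ERT}). Extending the ground field does
not change the graded dimensions of $\Tor^{R(cP)}_i(k,k)$, so $R(cP)$ is Koszul
over finite fields as well.

If $P$ is a simplex, then over any field we may choose both the $y_i$ and the
basis $W$ to consist of monomials. The generators $w\mu$ are then exactly the
monomials of the lattice points of $cP$.
\end{proof}

\subsection{Sharpness}\label{S:sharp}
We close with two classical examples (compare~\cite{EW,BGT}). For $d\geq3$, let
$e_1,\dots,e_d$ be the standard basis of $\bR^d$ and let
\[
P=\conv\{0,e_1,\dots,e_{d-1},p\},\qquad p=(1,\dots,1,d-1).
\]
Suppose that $u$ is a lattice point of $cP$ with last coordinate one. Then
\[
u=\frac{1}{d-1}\,p+\sum_{i<d}\mu_ie_i,\qquad \mu_i\geq0,\qquad
\frac{1}{d-1}+\sum_{i<d}\mu_i\leq c .
\]
Each $\mu_i+1/(d-1)$ is a positive integer, so $\mu_i\geq(d-2)/(d-1)$, and it
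follows that $c>d-2$. On the other hand, $(1,\dots,1)$ lies in $jP$ for all
$j\geq d-1$. The last coordinate is non-negative on $P$, so for $c\leq d-2$ this
point is not a sum of lattice points of $cP$. Hence, for $1\leq c\leq d-2$, the
ring $R(cP)$ is not generated in degree one and is not Koszul.

For $d=2$, the triangle $\conv\{e_1,e_2,-e_1-e_2\}$ has four lattice points, and
its toric ideal is generated by a cubic. So the hypothesis $d\geq3$ cannot be
dropped from Theorem~\ref{T:koszul}, and the bound $c\geq d$ of
Theorem~\ref{T:binomial} is exact for polygons.

Table~\ref{Ta:bounds} lists the least positive integer $c_0$ such that each
property holds for all lattice polytopes $P$ of dimension $d$ and all
$c\geq c_0$. In every row we require $cP$ to be normal.

\begin{table}[ht]
\caption{Optimal dilation factors}
\label{Ta:bounds}
\begin{tabular}{|l|c|c|}
\hline
Property of $cP$ & $d=2$ & $d\geq3$\\
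\hline\hline
Koszul Ehrhart ring & $2$ & $d-1$\\
Quadratic Gr\"obner basis in some variables ($k$ infinite) & $2$ & $d-1$\\
Quadratic Gr\"obner basis in the variables $x_u$ & $2$ & $d-1$ or $d$\\
\hline
\end{tabular}
\end{table}

\end{document}
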